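\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\title{Tight Sample Bounds for Item Pricing in Combinatorial Auctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many samples a seller needs in order to price $m$ items for independent XOS buyers. Rubinstein and Singla (2026) obtained a truthful $(2+\eps)$-approximation to the optimal welfare from $O(\eps^{-2}\log(\log m/\eps))$ samples. We improve this bound and determine the right dependence on $m$.
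\begin{itemize}
\item The same guarantee needs only $O(\log(1/\eps)\log\log m+\eps^{-2})$ samples, so the factor multiplying $\log\log m$ is exponentially smaller. The mechanism runs in polynomial time with demand and XOS queries. Without XOS queries, $O(\eps^{-1}\log\log m+\eps^{-2})$ samples suffice.
\item Every constant approximation by item prices requires $\Omega(\log\log m)$ samples, even if prices are personalized and depend on the valuations of all earlier buyers. With one sample, or in the secretary model, such mechanisms lose a factor $\Omega(\log\log m/\log\log\log m)$. This nearly matches the known $O(\log\log m)$ upper bound.
\end{itemize}
The upper bounds replace calibration by a pairing of the rounds in which an item sells with the rounds in which it does not. The lower bound builds buyers who read the seller's knowledge off the prices and stay one step ahead of it.
\end{abstract}

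\section{Introduction}

In a combinatorial auction, a seller divides $m$ items among $n$ buyers who have private values for bundles, with the aim of maximizing the total value. A simple way to respect the buyers' incentives is to put a price on each item and let the buyers shop one after another. No buyer can influence the prices she sees, so the mechanism is universally truthful. The question is how much the seller must know in order to choose good prices.

\paragraph{Item prices from samples.}
Suppose that the buyers have independent XOS valuations. If the distributions are known, Feldman, Gravin, and Lucier~\cite{FGL15} show that item prices recover half of the expected optimum. This is best possible already for one item. D\"utting, Kesselheim, Lucier, Reiffenh\"auser, and Singla~\cite{DKLRS24} get within $\eps$ of this guarantee from polynomially many samples. Rubinstein and Singla~\cite{RS26} reduce the number of samples to
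\begin{equation}\label{eq:RS}
O\big(\eps^{-2}\log\log m+\eps^{-2}\log(1/\eps)\big)
\end{equation}
with a polynomial-time mechanism. They also give truthful $O(\log\log m)$-approximations from a single sample and in the random-order model.

\paragraph{Is the number of items relevant?}
For one item, one sample gives the optimal factor $2$~\cite{RWW20}. If incentives are ignored, one sample gives a constant factor for any number of items~\cite{DKLRS24,CD26a}. It is therefore natural to expect that item prices can be learned from a number of samples that does not depend on $m$. We show that they cannot.

\subsection{Our Results}

A sample is an independent draw of the whole valuation profile, and $\OPT$ is the optimal welfare. Section~\ref{sec:model} gives the remaining definitions. We assume $m\ge4$ throughout.

\begin{theorem}[Main theorem]\label{thm:main}
Let independent XOS buyers arrive in a fixed known order, and let $\eps\in(0,1/2)$. There is a universally truthful mechanism that posts one random vector of item prices and satisfies $\E[\ALG]\ge(1/2-\eps)\E[\OPT]$. It can be implemented in polynomial time in either of the following ways:
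\begin{enumerate}[label=(\roman*)]
\item with $O(\log(1/\eps)\log\log m+\eps^{-2})$ samples, using value, demand, and XOS queries;
\item with $O(\eps^{-1}\log\log m+\eps^{-2})$ samples, using only value and demand queries.
\end{enumerate}
\end{theorem}

Both bounds improve both terms of~\eqref{eq:RS}. Part~(ii) uses the same oracles as~\cite{RS26}. Part~(i) needs the extra oracle only for its running time, and for submodular buyers value queries simulate it.

Our second result shows that the dependence on $m$ is optimal. It applies to \emph{adaptive item pricing}, in which an unbounded seller chooses new prices for each buyer after seeing the full valuations of all earlier buyers.

\begin{theorem}[Lower bound]\label{thm:lower}
Let $\rho\ge2$ and $T\ge0$. Suppose that an adaptive item-pricing mechanism with $T$ samples satisfies $\E[\ALG]\ge\E[\OPT]/\rho$ on every instance with $m$ items and $\lfloor28\rho\rfloor+1$ i.i.d.\ XOS buyers. Then
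\[
\log\log m=O\Big(\rho\,(T+1)\cdot\min\big\{\rho\log\rho,\ \log(\rho(T+1))\big\}\Big).
\]
In particular, every constant approximation requires $\Omega(\log\log m)$ samples.
\end{theorem}

Thus the sample complexity of item pricing is $\Theta(\log\log m)$ for every fixed $\eps$. The construction also shows that the other two mechanisms of~\cite{RS26} are nearly optimal in their class.

\begin{theorem}[Single sample and random order]\label{thm:ssro}
Consider adaptive item-pricing mechanisms that may also offer any buyer the bundle of all remaining items at a single price. For XOS buyers, every such mechanism has approximation ratio $\Omega(\log\log m/\log\log\log m)$, both with one sample and in the random-order model.
\end{theorem}

Two questions remain open. We do not know whether the factor $\log(1/\eps)$ or the term $\eps^{-2}$ in Theorem~\ref{thm:main} is necessary. Also, our lower bounds do not cover truthful mechanisms with arbitrary bundle prices; see the end of Section~\ref{sec:ssro}.

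\subsection{Further Related Work}

\textbf{Few samples without incentives.}
Chawla and Dang obtain single-sample ratios of $6\sqrt3$ for XOS buyers~\cite{CD26a} and $120$ for subadditive buyers~\cite{CD26b}. Their algorithms inspect the arriving buyer's valuation and do not post prices. Theorem~\ref{thm:ssro} separates item pricing from such algorithms.

\textbf{Prior-free pricing.}
Learning prices from earlier buyers underlies the truthful mechanisms of~\cite{AS19,AKS21,RS26}. Braverman, Mao, and Weinberg~\cite{BMW16} prove an $\Omega(\log m/\log\log m)$ lower bound for non-adaptive prices. We are not aware of an earlier superconstant lower bound for XOS buyers when prices may adapt to samples and to earlier valuations.

\textbf{Sources of the techniques.}
Our welfare accounting is that of~\cite{FGL15}. Running one online learner per item and posting the prices of a random training round is the approach of~\cite{RS26}. Our first learner is related to binary search with backtracking~\cite{FRPU94}, and our second is an instance of multiplicative weights~\cite{LW94}. The lower bound draws on the mistake tree for thresholds~\cite{Lit88}, on the way adaptive queries use up samples in~\cite{HU14,SU15}, and on recursive secret sharing~\cite{BL88}.

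\section{Model and Technical Overview}

\subsection{Model}\label{sec:model}

Let $M$ be the set of items. A valuation $v$ is XOS if it is the maximum of finitely many nonnegative additive functions, called \emph{clauses}. An additive function $a\ge0$ \emph{supports} $S$ if $a\le v$ and $a(S)=v(S)$. Buyer $i$ draws $v_i$ from an unknown distribution $D_i$, independently of the others. We assume $\E[\OPT]<\infty$.

At prices $p\in[0,\infty]^M$, a buyer takes a bundle maximizing $v(S)-p(S)$. Items that are already sold have price $\infty$. In the upper bounds, ties are broken by a fixed order on bundles with the empty set first. The lower bounds allow any tie-breaking rule.

An \emph{adaptive item-pricing mechanism} chooses the prices for buyer $i$ as an arbitrary function of its random coins, the samples, and $v_1,\dots,v_{i-1}$. In the \emph{random-order model} there are no samples, the profile is fixed adversarially, and the buyers arrive in uniformly random order.

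\paragraph{Oracle access.}
On a sampled valuation, a value query returns $v(S)$, a demand query returns the bundle bought at given prices, and an XOS query returns a clause supporting a given bundle. Running time counts queries and arithmetic operations, including square roots.

\paragraph{The mechanism at a glance.}
Both of our mechanisms have the following form.
\begin{enumerate}
\item \emph{Preprocessing.} Use $K$ samples to fix the scale of the prices.
\item \emph{Training.} In round $t$, each item's learner names a price $p^t_j$. Simulate the sale at prices $p^t$ on a new sample. Tell learner $j$ only the bit $s^t_j$, which is $1$ if $j$ sold and $0$ otherwise.
\item \emph{Deployment.} Choose round $t$ with a prescribed probability $\lambda_t$, and post $p^t$ to the real buyers.
\end{enumerate}
The posted prices do not depend on any real buyer, so the mechanism is universally truthful.

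\subsection{Technical Overview}

Let $\mu$ be an item's expected contribution to the optimum. The accounting of~\cite{FGL15} credits the item with $p$ when it sells at price $p$, and with at least $(\mu-p)_+$ when it does not. The learner wants an average credit of $\mu/2$ without knowing $\mu$. Rubinstein and Singla achieve this by calibrating the sale probability to $1/2$ across all cuts of a price grid, with error $\sqrt{(\log\log m)/T}$ after $T$ rounds.

\paragraph{Idea 1: pairing rounds.}
A sale at price $p$ and a non-sale at price $h\ge p$ together earn at least $\mu-(h-p)$, whatever $\mu$ is. We keep the unmatched non-sales on a stack and price just below the top. The step below the top depends on the revenue so far. It performs a binary search on the scale of $\mu$ when revenue is low, and it becomes a small gradient step when revenue is high. The two costs add, giving error $(\log\log m)/T+1/\sqrt T$.

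\paragraph{Idea 2: the search pays for itself.}
Sampled optimal allocations reveal the scale of $\mu$, unless $\mu$ comes from rare high values. A rare high value tolerates prices well above $\mu$, so such an item can earn $2\mu/3$ per round once its learner has located $\mu$. This surplus repays the search. We give the training rounds geometrically decreasing probabilities, so that a search that starts too late to be repaid has probability only $O(\eps)$.

\paragraph{Idea 3: prices reveal what the seller knows.}
In our hard instance, almost all welfare comes from a rare jackpot buyer whose per-item values are described by hidden digits. Ordinary buyers have negligible value, but they take the jackpot's items if these are too cheap. To keep them out without excluding the jackpot, the seller must use the digits she knows. An XOS buyer can read those digits from the prices of some items and use them as a key to one more digit of other items. The seller can imitate this on her samples, but each further digit costs her a new sample. A real buyer is therefore always one digit ahead.

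\section{Learning Prices by Pairing Rounds}\label{sec:pairing}

\subsection{From Training Rounds to Welfare}

A \emph{benchmark} assigns to each profile $v$ a solution $x$ of the configuration LP,
\[
x_{i,S}\ge0,\qquad \sum_Sx_{i,S}\le1\ \text{ for all }i,\qquad \sum_{i}\sum_{S\ni j}x_{i,S}\le1\ \text{ for all }j,
\]
with $\sum_{i,S} x_{i,S}v_i(S)\ge\OPT(v)$. It also assigns clauses $a^{i,S}$ supporting $S$ in $v_i$. An optimal allocation is one example. Define a random variable $w_j$ as follows. Draw $v$, choose each pair $(i,S)$ with $j\in S$ with probability $x_{i,S}$, and put $w_j=a^{i,S}_j$. If no pair is chosen, put $w_j=0$. Let
\[
\mu_j=\E[w_j],\qquad \phi_j(p)=\E[(w_j-p)_+]\ge(\mu_j-p)_+,\qquad V=\sum_j\mu_j\ge\E[\OPT].
\]
The \emph{gain} of item $j$ in round $t$ is $g^t_j=p^t_js^t_j+\phi_j(p^t_j)(1-s^t_j)$.

\begin{lemma}[Welfare certificate]\label{lem:cert}
For every benchmark, $\E[\ALG]\ge\sum_j\E\big[\sum_t\lambda_tg^t_j\big]$.
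\end{lemma}

\begin{proof}
Fix prices $p$, and let $q_j$ be the probability that $j$ sells. The expected revenue is $\sum_jp_jq_j$.

For buyer $i$, apply the benchmark to $v_i$ and an independent copy of the other valuations. Choose $S$ with probability $x_{i,S}$, and the empty set with the remaining probability. Buyer $i$ could buy the available items of $S$ with $a^{i,S}_j>p_j$. Availability depends only on earlier buyers, so it is independent of $(S,a^{i,S})$. Item $j$ is available with probability at least $1-q_j$. Summing over buyers, the expected utility is at least $\sum_j(1-q_j)\phi_j(p_j)$.

Welfare is revenue plus utility. The sample of round $t$ is independent of $p^t$, so $\E[s^t_j\mid p^t]$ is exactly $q_j$ at prices $p^t$. Averaging over $t$ proves the lemma.
\end{proof}

Let $\Gamma$ be the largest value of any buyer for a single item in the $K$ preprocessing samples. Call a training round \emph{exceptional} if its sample has a single-item value above $\Gamma$. If $\Gamma=0$, both mechanisms use zero prices in every round.

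\begin{observation}\label{obs:scale}
We have $\E[\Gamma]\le KV$, and each round is exceptional with probability at most $1/(K+1)$. In a round that is not exceptional, no item sells at a price above $\Gamma$, and if $\Gamma=0$ then $g^t_j=\mu_j$ for all $j$.
\end{observation}

\begin{proof}
Every single-item value is at most the optimum of its profile, which gives the first claim. The second follows by symmetry among $K+1$ samples. By subadditivity, a buyer takes $j$ only if $v(\{j\})\ge p_j$. Finally, if all single-item values are zero, every buyer takes the empty set.
\end{proof}

\subsection{The Stack Learner}

The learner has parameters $0<W_0\le B$. It keeps a stack of prices, initially empty, and a number $W$, initially $W_0$. If the stack is empty, it names the price $p=B$. If the top of the stack is $h$, it names
\begin{equation}\label{eq:step}
p=\frac{h}{1+\sqrt{h/W}}.
\end{equation}
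After a non-sale, it pushes $p$. After a sale, it adds $p$ to $W$ and pops the stack. A sale with an empty stack pops nothing and is called an \emph{overflow}.

\begin{theorem}[Stack learner]\label{thm:stack}
There is an absolute constant $c$ with the following property. For every sequence of $T$ sale bits that causes $F$ overflows, and every $\mu\ge0$,
\[
\sum_{t=1}^T\Big(p^ts^t+(\mu-p^t)_+(1-s^t)\Big)\ \ge\ \frac\mu2(T-F)-c\mu\big(\sqrt T+\Lambda\big)-W_0,
\qquad \Lambda:=\log_2\log_2\frac{4B}{W_0}.
\]
\end{theorem}

We first use this theorem and then prove it.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Take $K=T$ and $\lambda_t=1/T$. If $\Gamma>0$, run the stack learner for every item with $B=2\Gamma$ and $W_0=\Gamma/(mT)$. Overflows occur only in exceptional rounds, and the expected number of these is at most $1$. Also $m\,\E[W_0]\le V$. Apply Theorem~\ref{thm:stack} with $\mu=\mu_j$ when $\Gamma>0$, and Observation~\ref{obs:scale} when $\Gamma=0$. Lemma~\ref{lem:cert} gives
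\[
\E[\ALG]\ge\left(\frac12-O\Big(\frac1{\sqrt T}+\frac{\log\log(8mT)}T\Big)\right)V.
\]
Since $\log\log(8mT)=O(\log\log m+\sqrt T)$, it suffices to take $T=O(\eps^{-1}\log\log m+\eps^{-2})$. The benchmark is never computed. The mechanism makes $nmT$ value queries and $nT$ demand queries.
\end{proof}

\subsection{Proof of the Stack Guarantee}

\begin{proof}[Proof of Theorem~\ref{thm:stack}]
The claim is immediate if $W_0\ge\mu T/2$ or if the revenue is at least $\mu T/2$. So assume neither. Then $W\le\mu T$ throughout.

Pair each sale that pops the stack with the non-sale that pushed the popped entry. If the sale has price $p$ and the entry is $h$, the two rounds contribute
\[
p+(\mu-h)_+\ \ge\ \mu-(\min\{h,\mu\}-p)_+.
\]
Call the last term the \emph{loss} of the pair. The unpaired rounds are the overflows and the non-sales left on the final stack. Such a non-sale contributes at least $\mu/2$ unless its price exceeds $\mu/2$. It remains to bound the number of these high entries and the total loss.

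\paragraph{High entries.}
Let the final stack be $B=h_1>h_2>\cdots$, and put $y_i=\mu T/h_i$. The price $h_{i+1}$ was computed from $h_i$ by~\eqref{eq:step} with $W\le\mu T$. Hence
\[
y_{i+1}\ge y_i+\sqrt{y_i},\qquad y_1\ge W_0/B.
\]
Since $y_{i+1}\ge\sqrt{y_i}$, we reach $y_i\ge1/2$ within $O(\Lambda)$ steps, and $y_i\ge1$ one step later. From then on $\sqrt{y_{i+1}}\ge\sqrt{y_i}+1/3$. High entries have $y_i<2T$, so there are $O(\Lambda+\sqrt T)$ of them.

\paragraph{Losses.}
Consider a sale with positive loss, so that $p<\mu$. Let $W$ be the value just before the sale.

First suppose $h\le W$. Then $h\le2p<2\mu$ and $p\le W$. The loss is at most
\[
h-p=p\sqrt{h/W}\le\sqrt{2\mu}\cdot\frac p{\sqrt W}\le3\sqrt{2\mu}\,\big(\sqrt{W+p}-\sqrt W\big).
\]
These terms telescope to $O(\mu\sqrt T)$.

Now suppose $h>W$. Then $p\ge\frac12\sqrt{hW}\ge W/2$. So $W<2\mu$, and the sale multiplies $W$ by at least $3/2$. There are two cases.
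\begin{itemize}
\item If $h\le\sqrt{\mu W}$, the loss is at most $\sqrt{\mu W}$. These losses are dominated by a geometric series with sum $O(\mu)$.
\item If $h>\sqrt{\mu W}$, put $z=\log_2(\mu/W)$. Then $-1<z\le2\log_2(B/W_0)$, because $\mu<h^2/W$. Since $p\ge\frac12\mu^{1/4}W^{3/4}$, the sale reduces $z$ to at most $\min\{\frac34z+1,\ z-\frac12\}$. The quantity $z$ never increases, so there are $O(\Lambda)$ such sales. Each loses at most $\mu$.
\end{itemize}
The total loss is $O(\mu(\sqrt T+\Lambda))$, as required.
\end{proof}

\section{Completing the Main Theorem}\label{sec:main}

We now prove Theorem~\ref{thm:main}(i). We need a second learner, which chooses among levels $0,\dots,J$. Levels collect points, and a level with $G$ points has weight $e^{-G/20}$. In each round, the \emph{search learner} plays the smallest level $q$ such that the levels $\ell\le q$ carry at least a tenth of the total weight. After a sale, every level $\ell\le q$ collects $20$ points. After a non-sale, every level $\ell\ge q$ collects one point.

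\begin{lemma}[Search learner]\label{lem:search}
After $T\ge100\ln(J+1)$ rounds, every level has at least $2T/3$ points.
\end{lemma}

\begin{proof}
The levels $\ell\ge q$ carry at least $9/10$ of the weight. Each round therefore multiplies the total weight by at most
\[
1-\min\big\{\tfrac1{10}(1-e^{-1}),\ \tfrac9{10}(1-e^{-1/20})\big\}\le e^{-0.0435}.
\]
So every level has at least $0.87T-20\ln(J+1)\ge 2T/3$ points.
\end{proof}

\subsection{The Mechanism}

The configuration LP can be solved in polynomial time with demand queries, and the solution returned has polynomial support~\cite{BN09}. We use this solution as the benchmark, with clauses obtained from XOS queries. One sample then lets us draw a copy of $w_j$ for every item $j$.

\paragraph{Preprocessing.}
Take $K=\lceil1/\eps\rceil$. Let $a_j$ be the largest of the $K$ sampled copies of $w_j$. Put $f_j=a_j+\Gamma/m$ and $J=\lceil\log_2m\rceil$.

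\paragraph{Epochs.}
Training has $H=\lceil\log_{4/3}(1/\eps)\rceil$ epochs. Epoch $e$ has probability $\pi_e$ and length $T_e$, where
\[
\pi_e=\frac{(3/4)^e}{\sum_{i=1}^H(3/4)^i},\qquad T_e=\big\lceil100\ln(J+1)+\eps^{-2}(3/4)^e\big\rceil.
\]
Each of its rounds has $\lambda_t=\pi_e/T_e$. The number of samples is
\[
K+\sum_eT_e=O(\log(1/\eps)\log\log m+\eps^{-2}).
\]

\paragraph{Learners.}
Suppose $\Gamma>0$. At the start of epoch $e$, item $j$ starts a new learner.
\begin{itemize}
\item If $j$ has never had an overflow, it runs the stack learner with $W_0=\eps^2f_j$ and $B=f_jT_e/(\eps\pi_e)$.
\item Otherwise it runs the search learner, with price $40\cdot2^q\,\Gamma/m$ at level $q$.
\end{itemize}
All of this takes polynomial time.

\subsection{Proof of Theorem~\ref{thm:main}(i)}

Let $\rho_j=\Prb[w_j>a_j\mid a_j]$ for an independent copy $w_j$. Let $\chi_e$ be the fraction of exceptional rounds in epoch $e$, and put $\chi=\sum_e\pi_e\chi_e$. Symmetry gives $\E[\rho_j]\le\eps$ and $\E[\chi]\le\eps$. Also $\E[a_j]\le K\mu_j$, so $\E[\sum_jf_j]\le2KV$. We show that in every execution and for every item,
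\begin{equation}\label{eq:item}
\sum_t\lambda_tg^t_j\ \ge\ \Big(\frac12-O(\eps+\rho_j+\chi)\Big)\mu_j-\eps^2f_j.
\end{equation}
Taking expectations and applying Lemma~\ref{lem:cert} then gives $\E[\ALG]\ge(1/2-O(\eps))V$. Rescaling $\eps$ finishes the proof. If $\Gamma=0$, inequality~\eqref{eq:item} follows from Observation~\ref{obs:scale}, so assume $\Gamma>0$.

\paragraph{Epochs before the first overflow.}
We have $\pi_e\ge\eps/4$ and $T_e\ge3/(4\eps)$. Thus $B/W_0=O(T_e^5)$ and $\Lambda=O(\sqrt{T_e})$. By Theorem~\ref{thm:stack}, the average gain in such an epoch is at least
\[
\big(\tfrac12-O(T_e^{-1/2})\big)\mu_j-\eps^2f_j.
\]
Moreover, $\sum_e\pi_eT_e^{-1/2}=O(\eps)\sum_e(3/4)^{e/2}=O(\eps)$. This proves~\eqref{eq:item} if $j$ never overflows.

\paragraph{An overflow with $\mu_j\le f_j/\eps$.}
The overflow round alone contributes $\lambda_tB=f_j/\eps\ge\mu_j$. All gains are nonnegative, so~\eqref{eq:item} holds.

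\paragraph{An overflow with $\mu_j>f_j/\eps$.}
In this case $a_j\le\eps\mu_j$, and therefore
\begin{equation}\label{eq:rare}
\phi_j(p)=\mu_j-\E[\min\{w_j,p\}]\ge\mu_j-a_j-\rho_jp\ge(1-\eps)\mu_j-\rho_jp.
\end{equation}
Let $\ell\le J$ be the largest level with $2^\ell\Gamma/m\le\mu_j$. It exists because $\mu_j>\Gamma/m$. We compare the points of level $\ell$ with the gains of item $j$ in a search epoch.
\begin{itemize}
\item A non-sale at a level $q\le\ell$ has price at most $40\mu_j$. By~\eqref{eq:rare}, it gains at least $(1-\eps-40\rho_j)\mu_j$.
\item If $\ell<J$, a sale at a level $q\ge\ell$ gains at least $20\mu_j$.
\item If $\ell=J$, a sale at a level $q\ge\ell$ has price above $\Gamma$, so the round is exceptional.
\end{itemize}
By Lemma~\ref{lem:search}, the average gain in search epoch $e$ is at least $(\frac23-O(\eps+\rho_j+\chi_e))\mu_j$.

Let $e^*$ be the epoch of the overflow, and bound its gain below by zero. Up to the error terms in~\eqref{eq:item}, the weighted gain is at least $\mu_j$ times
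\[
\frac12\sum_{e<e^*}\pi_e+\frac23\sum_{e>e^*}\pi_e
=\frac12-\frac{\pi_{e^*}}2+\frac16\cdot3(\pi_{e^*}-\pi_H)
=\frac12-\frac{\pi_H}2.
\]
Since $\pi_H=O(\eps)$, this proves~\eqref{eq:item}.\qed

\section{The Lower Bound}\label{sec:lower}

Fix $n\ge2$ and $T\ge0$, and put $d=n(T+1)$ and $\delta=1/(nd)$. The seller sees at most $d-1$ valuations before any real buyer arrives at her prices. We use one of two parameter choices, where $k\in[R]$ and $0\le r\le d$:
\begin{align*}
\text{(A)}\quad&\eta=1/n,&&C=20/\eta,&&R=nd,\quad N=C^{4R},&&G_{k,r}=C^{2R+2k-r};\\
\text{(B)}\quad&\eta=1/(nd),&&C=20/\eta,&&N=C^{2d+2},\quad R=nN,&&G_{k,r}=C^{2d+2-r}.
\end{align*}
In both cases the $G_{k,r}$ are even integers, and
\begin{equation}\label{eq:params}
G_{k,r-1}=CG_{k,r},\quad G_{k,0}\le N,\quad 2^{G_{k,d}}\ge N^7,\quad N\ge\max\{C,nd\}^4,\quad R\le nN.
\end{equation}
Only Lemma~\ref{lem:count} distinguishes the two choices.

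\begin{theorem}[Hard instance]\label{thm:hard}
For either choice, there is a randomly constructed distribution $D$ over XOS valuations on at most $2^{N^3}/N$ items with the following properties, where all $n$ buyers draw from $D$.
\begin{enumerate}[label=(\alph*)]
\item For every outcome of the construction, all valuations satisfy $v(M)\le R$, and $\E[\OPT]\ge n\delta R/2$.
\item On average over the construction, every adaptive item-pricing mechanism with $T$ samples has $\E[\ALG]\le14\delta R$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $n=\lfloor28\rho\rfloor+1$. If $m\ge2^{N^3}$, pad the hard instance with worthless items. For some $D$, the mechanism then obtains at most $(28/n)\E[\OPT]<\E[\OPT]/\rho$, a contradiction. Hence $\log\log m=O(\log N)$ for both choices. Choice~(A) has $\log N=O(n^2(T+1)\log n)$. Choice~(B) has $\log N=O(n(T+1)\log(n(T+1)))$.
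\end{proof}

\subsection{The Construction}

\paragraph{Shelves and blocks.}
The items lie on \emph{shelves}, which are arranged in \emph{tiers} $1,\dots,R$. Tier $k$ has $1/\omega_k$ shelves, where $\omega_k=N^{-9(R+1-k)}$. The items on a shelf are indexed by $\{0,1\}^{2N}$. In total there are at most $2^{2N+1}N^{9R}\le2^{N^3}/N$ items.

A \emph{block of depth $b$} is the set of items on one shelf with a given prefix of length $b$. For a block $P$ in tier $k$, let $e_P$ be the additive valuation that spreads total value $\omega_k$ evenly over $P$.

\paragraph{Slots and gadgets.}
There are $nd$ ordinary \emph{types} of buyer. Each tier has as many \emph{slots} as shelves. Each slot $A$ has a set $\ex(A)$ of excluded types. We define a fixed forest on the slots, working from tier $R$ downward.

For a slot $A$ in tier $k$ and each type $y\notin\ex(A)$, we create the following \emph{gadgets of type $y$ at $A$}:
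\begin{itemize}
\item one \emph{base gadget};
\item one $(k',r,g)$-\emph{gadget} for every $1\le k'<k$, every $1\le r\le d-1$, and every integer $0\le g\le N$.
\end{itemize}
A $(k',r,g)$-gadget receives $s=N^{9(k-k')-6}\ge N^3$ previously unused slots of tier $k'$, called its \emph{sensors}. Each sensor $B$ has $\ex(B)=\ex(A)\cup\{y\}$. Slots that never become sensors are \emph{roots}, and they exclude no type.

A slot has at most $Rd(N+1)\le N^3$ gadgets of each type. The fraction of any tier used as sensors is at most
\begin{equation}\label{eq:few}
nd\cdot Rd(N+1)\cdot N^{-6}\le N^{-2},
\end{equation}
so there are enough slots.

\paragraph{Secrets.}
All random choices below are independent. In each tier, assign the shelves to the slots by a uniformly random bijection. A slot $A$ in tier $k$ then draws its \emph{secret}: a uniform item $j_A$ on its shelf and uniform digits $z_1,\dots,z_d\in\{0,\dots,C-1\}$.

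For $0\le r\le d$, let $L^r_A$ be the block of depth $\sum_{t\le r}z_tG_{k,t}$ that contains $j_A$. Write $L_A=L^d_A$, and let $b_A<G_{k,0}$ be its depth. The block $L^r_A$ determines $z_1,\dots,z_r$ and all the earlier blocks.

\paragraph{Clauses.}
The base gadget at $A$ has the single clause $N^{-7}e_{L^1_A}$.

Now consider a $(k',r,g)$-gadget at $A$. Each of its sensors $B$ draws a fair bit $\xi_B$. Let $b'_B$ be obtained from $b_B$ by replacing the digit $z_r$ of $B$ with $(z_r-\xi_B)\bmod C$. Let $Q_B$ be the block of depth $b'_B+G_{k',r}$ that contains $j_B$.

The gadget has a \emph{table} that gives a key $\kappa^P\in\{0,1\}^s$, indexed by the sensors, to each block $P$ on the shelf of $A$. The \emph{true block} $L^{r+1}_A$ has key $(\xi_B)_B$. Every other block has a uniformly random \emph{decoy key}. The gadget has one clause for each block $P$, namely
\[
a^P=2^{-g}\Big(N^{-7}e_P+\sum_{B:\ \kappa^P_B=0}e_{Q_B}\Big).
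\]

\paragraph{The distribution.}
A gadget's value is the maximum of its clauses. The valuation $v_y$ of type $y$ is the sum of the values of all gadgets of type $y$. It is XOS, and its clauses are obtained by choosing one clause per gadget and adding. By~\eqref{eq:few},
\begin{equation}\label{eq:small}
v_y(M)\le R\,(N^3N^{-7}+N^{-2})\le\delta R/n.
\end{equation}
The \emph{jackpot} is the additive valuation $v^\star=\sum_Ae_{L_A}$, which has $v^\star(M)=R$.

A draw from $D$ picks a uniformly random type and then, independently with probability $\delta$, replaces it by the jackpot. Therefore $\E[\OPT]\ge(1-(1-\delta)^n)R\ge n\delta R/2$. This proves Theorem~\ref{thm:hard}(a).

\subsection{What the Seller Knows}

The \emph{clean run} is the execution in which no sample and no real buyer is replaced by the jackpot. Fix a real buyer in this run. Fix also the mechanism's coins and the types of all the draws. Let $X$ be the set of types of the samples and earlier buyers, so $|X|\le d-1$. Let $x$ be the current buyer's type. Until Section~\ref{sec:finish} we assume $x\notin X$. The prices $p$ that she faces are a function of $(v_y)_{y\in X}$.

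The \emph{$X$-tree} of a slot $A$ consists of $A$ and the $X$-trees of all sensors of the gadgets at $A$ with type in $X$. Let $\calD(A)$ list the data of all gadgets with type in $X$ at slots of this tree. The data of a base gadget is its clause. The data of any other gadget is its table and its blocks $Q_B$.

\begin{lemma}[One digit per type]\label{lem:hide}
Condition on the assignment of shelves, and let $f=|X\setminus\ex(A)|$. The conditional law of $\calD(A)$ given the secret of $A$ depends only on $L^f_A$.
\end{lemma}

\begin{proof}
We use induction on $f$. If $f=0$, there is no data. Let $f\ge1$. Given the secret of $A$, the different gadgets at $A$, each taken with the trees below it, are independent. So we may treat them separately.

The base gadgets and the $(k',r,g)$-gadgets with $r<f$ use the secret only through $L^1_A,\dots,L^f_A$.

Consider a $(k',r,g)$-gadget with $r\ge f$ and one of its sensors $B$. Since $|X\setminus\ex(B)|=f-1\le r-1$, induction shows that the law of $\calD(B)$, given $\xi_B$ and the secret of $B$, depends only on $L^{r-1}_B$. Both $L^{r-1}_B$ and $Q_B$ are functions of $(j_B,b'_B)$. This pair is independent of $\xi_B$, because the $r$th digit of $B$ is uniform. Thus $(Q_B,\calD(B))$ is independent of $\xi_B$.

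Different sensors are independent. Hence the true key is uniform and independent of the remaining data, exactly like a decoy key. The joint law of the gadget's data and the data below it therefore does not depend on which block is true.
\end{proof}

Let $U_k$ consist of the tier-$k$ slots that are either roots or sensors of a type-$x$ gadget at a root. Put $U=\bigcup_kU_k$. Let $\calG$ be the $\sigma$-field generated by $(v_y)_{y\in X}$ and the \emph{unordered} sets $\{L^{d-1}_A:A\in U_k\}$ for $k\in[R]$. The prices $p$ are $\calG$-measurable.

\begin{lemma}[Sensors look like roots]\label{lem:posterior}
Conditional on $\calG$, the following hold.
\begin{enumerate}[label=(\alph*)]
\item In each tier, the blocks $L^{d-1}_A$ are assigned to the slots of $U_k$ by an independent uniform bijection.
\item Given these assignments, the items $j_A\in L^{d-1}_A$ and the last digits of the slots $A\in U$ are uniform and mutually independent.
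\item The bits and decoy keys of the type-$x$ gadgets at roots are uniform and independent, also of the variables in (a) and (b).
\end{enumerate}
\end{lemma}

\begin{proof}
A slot of $U$ excludes no type of $X$, and it is not a sensor of a gadget with type in $X$. The $X$-trees of the slots of $U$ are therefore disjoint, and those with tops in the same $U_k$ are isomorphic. Permute the shelves, secrets, and random choices of the gadgets with type in $X$ among these isomorphic trees. This preserves their joint law and leaves every $v_y$ with $y\in X$ unchanged, which proves (a).

Given the shelves, these trees are independent of each other and of all gadgets with type in $X$ outside them. So (b) follows from Lemma~\ref{lem:hide} and $|X|\le d-1$. The variables in (c) do not enter any gadget with type in $X$.
\end{proof}

For an item with $v^\star_j>0$, define
\[
\gap(j)=\log_2(v^\star_j/p_j)\in[-\infty,\infty].
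\]
The jackpot buys $j$ only if $\gap(j)\ge0$. Let $\alpha_k$ be the law of $\gap(j_A)$ given $\calG$, for $A\in U_k$. By Lemma~\ref{lem:posterior}(a), it does not depend on $A$.

We have $v^\star_{j_A}=\omega_k2^{b_A-2N}$. Given $\calG$, $L_A^{d-1}$, and $j_A$, the depth $b_A$ is uniform on $C$ values spaced $G_{k,d}$ apart. Hence
\begin{equation}\label{eq:spread}
\alpha_k(J)\le4/C\qquad\text{for every interval $J$ of length at most $3G_{k,d}$}.
\end{equation}

\subsection{What a New Buyer Buys}

Consider a $(k',r,g)$-gadget of type $x$ at a slot $A$ of tier $k$. For a sensor $B$ and a block $P$ on the shelf of $A$, define the normalized utility and the score
\[
u_B=\frac1{|Q_B|}\sum_{j\in Q_B}\Big(1-\frac{p_j}{2^{-g}\omega_{k'}/|Q_B|}\Big)_+\in[0,1],
\qquad
\sigma(P)=\sum_B\Big(\frac12-\kappa^P_B\Big)u_B.
\]
The gadget \emph{unlocks} if the score of its true block exceeds every other score by more than $s/N$.

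\begin{lemma}[Purchases]\label{lem:buy}
The buyer takes every $j\in L_A$ with $\gap(j)\ge g+2G_{k,r+1}$ if the gadget unlocks. If $A$ is a root, she always takes every $j\in L_A$ with $\gap(j)\ge2G_{k,1}$.
\end{lemma}

\begin{proof}
Let $S$ be her bundle, and let $a$ be a clause of $v_x$ supporting $S$. Since $S$ maximizes utility, $a$ maximizes $\sum_j(a_j-p_j)_+$ among the clauses, and $S$ contains every item with $a_j>p_j$.

Suppose that $a$ uses a block $P$ other than the true block in our gadget. Switch it to the true block. No other gadget of type $x$ touches the shelves of the sensors, because the sensors exclude $x$ and belong to only one gadget. The utility on these shelves therefore rises by more than $2^{-g}\omega_{k'}s/N=2^{-g}N^{-7}\omega_k$. The utility on the shelf of $A$ falls by at most $2^{-g}N^{-7}\omega_k$, the total value of the part removed. This contradicts maximality, so $a$ uses the true block.

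The depths of $L_A$ and $L^{r+1}_A$ differ by less than $G_{k,r+1}$. For $j\in L_A$, the bounds in~\eqref{eq:params} now give
\[
a_j>2^{-g}N^{-7}2^{-G_{k,r+1}}v^\star_j\ge2^{-g-2G_{k,r+1}}v^\star_j.
\]
This proves the first claim. The base gadget gives the second by the same calculation with $g=r=0$.
\end{proof}

Call a triple $(k',r,g)$, with $1\le r\le d-1$ and $g\in\{0,\dots,N\}$, \emph{active} if
\[
\alpha_{k'}\big([g-G_{k',r}/2,\ g]\big)\ge\eta.
\]
Let $\mathcal E$ be the event that, for all $k$ and all $r\le d-1$, at most a $2/C$ fraction of the slots of $U_k$ have $z_r=0$. This event is $\calG$-measurable. Since $|U_k|\ge N^9/2$, Chebyshev's inequality and a union bound give $\Prb[\mathcal E^c]\le2RdC/N^9\le1/n$.

\begin{lemma}[Reading the prices]\label{lem:read}
Condition on $\calG$, and suppose that $\mathcal E$ holds and $(k',r,g)$ is active. At any fixed root in a tier $k>k'$, the $(k',r,g)$-gadget of type $x$ unlocks with probability at least $1-1/n$.
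\end{lemma}

\begin{proof}
Write $G=G_{k',r}$. Fix a sensor $B$, which lies in $U_{k'}$, and let $Y=\gap(j_B)$. By Lemma~\ref{lem:posterior}, $Y$ has law $\alpha_{k'}$ and is independent of $\xi_B$.

If $\xi_B=0$, then $Q_B$ has depth $b_B+G$, and $j_B$ is uniform in it. If $\xi_B=1$ and the $r$th digit of $B$ is nonzero, then $Q_B=L_B$. The digit is zero with probability at most $2/C$. Therefore
\[
\E[u_B\mid\xi_B=0]=\E\big[(1-2^{g-G-Y})_+\big],\qquad
\E[u_B\mid\xi_B=1]\le\E\big[(1-2^{g-Y})_+\big]+\frac2C.
\]
The first integrand is never smaller than the second. It is larger by at least $1/2$ when $Y\in[g-G/2,g]$. Hence
\[
\E\big[(\tfrac12-\xi_B)u_B\big]\ge\frac14\Big(\frac\eta2-\frac2C\Big)=\frac\eta{10}.
\]
The true score is a sum of $s$ such terms. Given the blocks $L^{d-1}_B$, the terms are independent, and the mean of each is the same function of its own block. These blocks are sampled without replacement, so all covariances are nonpositive. The variance of the true score is thus at most $s/4$. By Chebyshev's inequality, the true score is below $\eta s/15$ with probability at most $225/(\eta^2s)\le N^{-2}$.

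Given the $u_B$, a decoy score is a sum of independent symmetric terms $\pm u_B/2$. By Hoeffding's inequality, it exceeds $\eta s/30$ with probability at most $\exp(-\eta^2s/450)\le e^{-N^2}$. There are at most $2^{2N+1}$ decoys.

With probability at least $1-1/n$, none of these events occurs. The margin is then at least $\eta s/30>s/N$.
\end{proof}

Define the $\calG$-measurable threshold
\[
h_k=\min\Big(\{2G_{k,1}\}\cup\{g+2G_{k,r+1}:\ (k',r,g)\text{ is active and }k'<k\}\Big).
\]
The last two lemmas say that at a typical root of tier $k$, the buyer takes every item whose gap is at least $h_k$. We next show that few items have a smaller nonnegative gap.

\begin{lemma}[Few tiers are protected]\label{lem:count}
For both parameter choices, $\frac1R\sum_k\alpha_k([0,h_k])\le7/n$.
\end{lemma}

\begin{proof}
\emph{Choice (A).} Call tier $k$ \emph{protected} if $\alpha_k([0,h_k])>6\eta$. We show by induction on $r\le d$ that $h_k\le3G_{k,r}$ whenever at least $r-1$ protected tiers lie below $k$. For $r=1$ this holds by definition.

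Suppose it holds for $r$, and let $k'$ be the $r$th protected tier. Then $\alpha_{k'}([0,3G_{k',r}])>6\eta$. By~\eqref{eq:spread}, this forces $r<d$. The interval is a union of six intervals of length $G_{k',r}/2$, so some triple $(k',r,g)$ with $g\le3G_{k',r}$ is active. For $k>k'$ we have $G_{k,r+1}\ge CG_{k',r}$, and hence
\[
h_k\le3G_{k',r}+2G_{k,r+1}\le3G_{k,r+1}.
\]
This completes the induction and shows that there is no $d$th protected tier. The average is at most $6\eta+d/R=7/n$.

\emph{Choice (B).} Here $G_{k,r}=G_r$ does not depend on $k$. Define $h_{R+1}$ by the same formula as the other thresholds. The $h_k$ are nonincreasing positive integers with $h_1\le N$. So all but at most $N$ tiers satisfy $h_{k+1}=h_k$.

Fix such a tier and write $h=h_k$. No triple $(k,r,g)$ with $g\le h-3G_{r+1}$ is active, since it would give $h_{k+1}<h$. As $h\le2G_1$,
\[
[0,h]\subseteq[h-3G_d,\,h]\ \cup\ \bigcup_{r=1}^{d-1}[h-3G_r,\ h-3G_{r+1}].
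\]
The nonnegative part of the $r$th interval in the union is covered by at most six intervals $[g-G_r/2,g]$ with integers $0\le g\le h-3G_{r+1}$. Each has mass less than $\eta$. Together with~\eqref{eq:spread}, this gives
\[
\alpha_k([0,h])\le6(d-1)\eta+4/C\le6/n.
\]
The average is at most $6/n+N/R=7/n$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}(b)}\label{sec:finish}

Say that item $j$ \emph{escapes} a real buyer in the clean run if her price satisfies $p_j\le v^\star_j$ and she does not buy $j$.

Suppose $x\notin X$, condition on $\calG$, and suppose that $\mathcal E$ holds. Let $A$ be a root of tier $k$. Apply Lemma~\ref{lem:buy}, and if necessary Lemma~\ref{lem:read}, to the gadget that attains $h_k$. Since $j_A$ is uniform in $L_A$, the expected fraction of $L_A$ that escapes is at most $\alpha_k([0,h_k])+1/n$.

By Lemma~\ref{lem:count}, the expected $v^\star$-value escaping at roots is then at most $8R/n$. The sensors carry $v^\star$-value at most $R/n$ by~\eqref{eq:few}. Each of the events $x\in X$ and $\mathcal E^c$ has probability at most $1/n$. So the expected $v^\star$-value that escapes any one buyer is at most $11R/n$.

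Let $p^i$ be the prices for buyer $i$ in the clean run. Each item is bought at most once, and therefore
\begin{equation}\label{eq:offers}
\E\Big[\sum_{i=1}^n\ \sum_{j:\ p^i_j\le v^\star_j}v^\star_j\Big]\le R+n\cdot\frac{11R}n=12R.
\end{equation}
We now bound the welfare of the actual run in three parts.
\begin{itemize}
\item Ordinary buyers contribute at most $\delta R$ in total, by~\eqref{eq:small}.
\item Buyer $i$ is a jackpot together with some sample or earlier buyer with probability at most $d\delta^2$. These events contribute at most $nd\delta^2R=\delta R$.
\item If buyer $i$ is a jackpot and no sample or earlier buyer is, she faces the prices $p^i$. This event has probability at most $\delta$ and is independent of the clean run. By~\eqref{eq:offers}, these events contribute at most $12\delta R$.
\end{itemize}
The total is at most $14\delta R$.\qed

\section{Single-Sample and Random-Order Consequences}\label{sec:ssro}

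\begin{proof}[Proof of Theorem~\ref{thm:ssro}]
Use choice~(B) with $T=1$, and take $1/\delta\le N$ independent copies of the hard instance, with disjoint buyers and disjoint items. There are at most $2^{N^3}$ items, and $\E[\OPT]\ge nR/2$.

At most one buyer receives a nonempty grand bundle, and she contributes at most $R$. For the remaining welfare, fix one copy and regard all other copies as part of the mechanism's coins. Regard a grand-bundle offer as a vector of infinite item prices. This copy then faces an adaptive item-pricing mechanism, so it contributes at most $14\delta R$ in expectation. In total $\E[\ALG]\le15R$, and the ratio is at least $n/30$.

Here $\log N=O(n\log n)$. For all large $m$, we can therefore choose $n=\Omega(\log\log m/\log\log\log m)$ with $2^{N^3}\le m$ and pad with worthless items. This proves the single-sample claim.

For random order, draw the profile from the same product distribution, and tell the mechanism in advance which copy each arrival belongs to. Within a copy, the valuations in order of arrival are still i.i.d., so the same bounds hold. A guarantee for every fixed profile would also hold in expectation over this distribution. This proves the second claim.
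\end{proof}

\paragraph{Bundle prices.}
The restriction to item prices in Theorem~\ref{thm:lower} cannot simply be dropped. For $n$ i.i.d.\ XOS buyers, consider the following rule, in the spirit of~\cite{KRTV13}. When a buyer arrives, run VCG on the remaining items among her and $n-1$ unused sampled valuations, breaking ties symmetrically. Implement only her bundle and payment.

This rule is universally truthful and uses $n-1$ samples. By symmetry, each remaining item goes to the real buyer with probability at most $1/n$. The XOS property then gives buyer $i$ expected value at least $\frac1n(1-\frac1n)^{i-1}\E[\OPT]$, for a total of at least $(1-1/e)\E[\OPT]$. However, the rule requires exact welfare maximization, and its number of samples grows with $n$. We leave open whether a truthful online mechanism can obtain a constant approximation from a number of samples independent of both $n$ and $m$.

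\end{document}
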